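\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\eps}{\varepsilon}

\title[Zeta functions in finite smoothness]{Dynamical zeta functions for Axiom A flows of finite smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every real $r\geq1$, we continue the Ruelle zeta function of a $C^r$ Axiom~A flow meromorphically to a half-plane given by a variational formula. This half-plane contains $\{\Re\lambda>h-r\theta/2\}$, where $h$ is the topological entropy and $\theta$ is the rate of hyperbolicity. No orientability is assumed. For every nontrivial basic set in dimension three the result is optimal: after a generic $C^r$ time change, the edge of the half-plane is a natural boundary.
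\end{abstract}

\maketitle

\addtocounter{section}{1}

Fix a real number $r\geq1$ and consider the flow $\varphi^t$ of a $C^r$ vector field $X$ on a compact $C^\infty$ manifold $\mathcal M$. The \textbf{Ruelle zeta function} is
\begin{equation}\label{e:zeta}
\zeta(\lambda)=\prod_{\gamma}\big(1-e^{-\lambda T_\gamma}\big),\qquad \Re\lambda\gg1,
\end{equation}
where $\gamma$ runs over primitive closed orbits other than fixed points and $T_\gamma$ is the period. For a basic hyperbolic set $K$, let $\zeta_K$ be the product over $\gamma\subset K$, and put
\begin{equation}\label{e:abscissa}
a_r(K)=\min_{\substack{p,q\geq0\\ p+q=r}}\ \sup_\mu\Big(h_\mu-\min\{p\chi_s(\mu),\,q\chi_u(\mu)\}\Big).
\end{equation}
Here $\mu$ runs over ergodic probability measures on $K$, $h_\mu$ is the entropy, and $\chi_s(\mu),\chi_u(\mu)>0$ are the weakest Lyapunov rates of contraction and expansion. If $K$ is a single closed orbit, we put $a_r(K)=-\infty$. Our main result is

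\begin{theo}\label{t:main}
Let $\varphi^t$ be an Axiom A flow. For each of its basic sets $K$, the function $\zeta_K$ continues meromorphically to $\{\Re\lambda>a_r(K)\}$. In particular, $\zeta$ continues meromorphically to
\begin{equation}\label{e:simple}
\Re\lambda>h-r\,\frac{\theta_s\theta_u}{\theta_s+\theta_u},
\end{equation}
where $h$ is the topological entropy and $\theta_s,\theta_u$ are the rates in~\eqref{e:hyp}.
\end{theo}

In dimension three, the abscissa~\eqref{e:abscissa} cannot be lowered:

\begin{theo}\label{t:sharp}
Let $\dim\mathcal M=3$ and let $K$ be a basic hyperbolic set which is not a single closed orbit. There is a residual set of $f\in C^r(\mathcal M;(0,\infty))$ such that, for the flow of $X/f$, the function $\zeta_K$ has no meromorphic continuation across any point of the line $\Re\lambda=a_r(K)$. Here $a_r(K)$ is also computed for $X/f$.
\end{theo}

The terminology is explained in~\S\ref{s:review}, which ends with an example.

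The question of meromorphy goes back to Smale~\cite{Smale}. Analytic flows were treated by Ruelle~\cite{Ruelle} (assuming analytic foliations), Rugh~\cite{Rugh} and Fried~\cite{Fried}, and $C^\infty$ Anosov flows by Giulietti--Liverani--Pollicott~\cite{GLP} and Dyatlov--Zworski~\cite{DZ}. Dyatlov--Guillarmou~\cite{DG16,DG18} obtained the continuation to $\mathbb C$ for $C^\infty$ Axiom~A flows with orientable stable and unstable bundles, and Borns-Weil--Shen~\cite{BS} removed the orientability. These continuation statements follow from Theorem~\ref{t:main} by letting $r\to\infty$. For growth bounds in Gevrey regularity, see J\'ez\'equel~\cite{J26}.

Less was known in finite smoothness. Pollicott~\cite{Pollicott} and Haydn~\cite{Haydn} continued $\zeta$ to a strip whose width does not grow with $r$. It is remarked in~\cite{DG18} that any given half-plane is reached when $r$ is large enough, with no value of $r$ specified. The best explicit result for large $r$ that we know of is~\cite[Theorem~2.1]{GLP}. For Anosov flows with $r>2$ and $\theta_s=\theta_u=\theta$, it gives
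$$
\Re\lambda>h-\frac\theta2\Big\lfloor\frac{r-1}2\Big\rfloor,
\qquad\text{whereas~\eqref{e:simple} reads}\qquad
\Re\lambda>h-\frac{\theta r}2 .
$$
Thus the width of the strip is more than doubled. A loss of a factor of two was already attributed to the method in~\cite{GLP}.

For hyperbolic diffeomorphisms, Kitaev~\cite{Kitaev} and Baladi--Tsujii~\cite{BT} proved bounds in which the exponents are subject to $p+q<r-1$. Formula~\eqref{e:abscissa} is modelled on the variational expression in~\cite{BT}, but gains a full derivative over it. Specially constructed systems whose zeta functions or determinants do not continue to $\mathbb C$ appear in Gallavotti~\cite{Gallavotti}, in~\cite{PP}, and in J\'ez\'equel~\cite{J20}, who uses them to discuss the sharpness of~\cite{BT}. Theorem~\ref{t:sharp} determines the exact domain for generic time changes, including those of transitive Anosov flows.

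To prove Theorem~\ref{t:main}, we use Bowen's coding to pass to a finite family of local hyperbolic maps, as in~\cite{Rugh,Fried,JZ,J26}. We split each map into entire pieces according to frequency and expand the contribution of every closed orbit in these pieces. The terms are grouped into blocks, and each block is given an integral kernel in the manner of Rugh and Fried. Frequency decompositions in this subject appear in~\cite{Kitaev,BT}, telescoping expansions in~\cite{Pollicott,Haydn}, and the grouping is a cluster expansion of the kind used in statistical mechanics. The main new step is Lemma~\ref{l:key}, which bounds the terms without losing a derivative. Theorem~\ref{t:sharp} combines Theorem~\ref{t:main} with Baire's theorem and the maximum principle.

We do not give a spectral interpretation of the zeros and poles, and we do not claim that~\eqref{e:abscissa} is optimal for every basic set in higher dimensions.

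\section{Review of hyperbolic flows}\label{s:review}

This section collects the classical results that we use. They need only $X\in C^1$; see~\cite{KH,PP} for background. For noninteger $r$, the space $C^r$ is the usual H\"older space. We fix a smooth Riemannian metric on $\mathcal M$.

\begin{defi}
A compact invariant set $K$ containing no zeros of $X$ is \textbf{hyperbolic} if there are a continuous invariant splitting $T_K\mathcal M=\mathbb RX\oplus E_s\oplus E_u$ and constants $C,\theta_s,\theta_u>0$ with
\begin{equation}\label{e:hyp}
\|d\varphi^t|_{E_s}\|\leq Ce^{-\theta_st},\qquad
\|d\varphi^{-t}|_{E_u}\|\leq Ce^{-\theta_ut},\qquad t\geq0.
\end{equation}
It is \textbf{basic} if, in addition, it is the largest invariant subset of one of its neighborhoods, it contains a dense orbit, and closed orbits are dense in it. The flow is \textbf{Axiom A} if its nonwandering set is the disjoint union of finitely many hyperbolic fixed points and a hyperbolic set $\mathcal K$ in which closed orbits are dense.
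\end{defi}

\begin{prop}[{\cite[\S II.5]{Smale}}]\label{p:spectral}
For an Axiom A flow, $\mathcal K$ is a finite disjoint union of basic sets.
\end{prop}

Call a basic set $K$ \emph{nontrivial} if it is not a single closed orbit. Then its entropy $h(K)$ is positive, and $E_s,E_u$ have constant ranks $n_s,n_u\geq1$. For an ergodic measure $\mu$ on $K$, the rates in~\eqref{e:abscissa} are the almost sure limits
$$
\chi_s(\mu)=-\lim_{t\to\infty}t^{-1}\log\|d\varphi^t|_{E_s(x)}\|,\qquad
\chi_u(\mu)=-\lim_{t\to\infty}t^{-1}\log\|d\varphi^{-t}|_{E_u(x)}\|.
$$
The functions $p\mapsto\sup_\mu(h_\mu-p\chi_s(\mu))$ and $q\mapsto\sup_\mu(h_\mu-q\chi_u(\mu))$ are continuous, strictly decreasing, and equal to $h(K)$ at $0$. Hence there are unique $p,q>0$ with $p+q=r$ and
\begin{equation}\label{e:pq}
a_r(K)=\sup_\mu\big(h_\mu-p\chi_s(\mu)\big)=\sup_\mu\big(h_\mu-q\chi_u(\mu)\big).
\end{equation}
In particular,
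\begin{equation}\label{e:compare}
h(K)-a_r(K)\geq\max(p\theta_s,q\theta_u)\geq r\,\frac{\theta_s\theta_u}{\theta_s+\theta_u}.
\end{equation}

If $f>0$ is $C^1$, then $K$ is also basic for $X/f$; see~\cite[\S17.4]{KH}. The new period of $\gamma$ is $\int_\gamma f\,dt$. The measure $\mu$ is replaced by the normalization of $f\mu$, and $h_\mu,\chi_s(\mu),\chi_u(\mu)$ are all divided by $\int f\,d\mu$. (For the entropy this is Abramov's formula.) Therefore $h(K)$ and $a_r(K)$ depend continuously on $f$ in the uniform norm.

\begin{defi}
A \textbf{coding} in $K$ consists of a two-sided subshift of finite type $(\Sigma,\sigma)$ and continuous maps $\tau:\Sigma\to(0,\infty)$, $\pi:\Sigma\to K$ with $\pi(\sigma\omega)=\varphi^{\tau(\omega)}(\pi\omega)$, such that the induced map from the suspension with roof $\tau$ to $K$ is finite-to-one. Its zeta function is that of the suspension flow:
\begin{equation}\label{e:coding-zeta}
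\exp\Big(-\sum_{m\geq1}\frac1m\sum_{\sigma^m\omega=\omega}e^{-\lambda(\tau(\omega)+\dots+\tau(\sigma^{m-1}\omega))}\Big).
\end{equation}
\end{defi}

The next statement is Bowen's symbolic dynamics, together with his version of Manning's counting argument.

\begin{prop}[{\cite{Bowen}, \cite[Chapter~9]{PP}}]\label{p:bowen}
If $K$ is a nontrivial basic set, then $\zeta_K$ is a finite product of zeta functions of codings in $K$ and of reciprocals of such functions. Moreover, there is a coding with $\Sigma$ irreducible and $\tau$ H\"older whose suspension maps onto $K$.
\end{prop}

Two more facts are needed in~\S\ref{s:sharp}. Put $\dist_T(x,y)=\max_{0\leq t\leq T}\dist(\varphi^tx,\varphi^ty)$. A set is $(T,\delta)$-\emph{separated} if $\dist_T(x,y)>\delta$ for any two of its points.

\begin{prop}\label{p:glue}
Let $K$ be a nontrivial basic set.
\begin{enumerate}
\item For each $\delta>0$ there is $D$ with the following property. Given $x_1,\dots,x_k\in K$ and $t_1,\dots,t_k>0$, there are $y\in K$ and $0=s_1<\dots<s_{k+1}$ such that $\varphi^{s_{k+1}}y=y$ and
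$$
0\leq s_{i+1}-s_i-t_i\leq D,\qquad \dist_{t_i}(\varphi^{s_i}y,x_i)\leq\delta\qquad(1\leq i\leq k).
$$
\item Let $\mu$ be ergodic and $\eps>0$. If $\delta$ is small enough and then $T$ is large enough, every set of $\mu$-measure at least $1/2$ has a $(T,\delta)$-separated subset with at least $e^{(h_\mu-\eps)T}$ points.
\end{enumerate}
\end{prop}

Part~(1) is the usual gluing property. It follows from the last sentence of Proposition~\ref{p:bowen}: extend the words coding the given segments by a fixed large number of letters on both sides, and join them cyclically by words of bounded length. Part~(2) is Katok's entropy formula~\cite[Theorem~1.1]{Katok}, applied to a map $\varphi^{t_0}$ for which $\mu$ is ergodic.

\begin{exam}
For the geodesic flow of a closed hyperbolic surface, $h=\theta_s=\theta_u=1$ and $a_r=1-r/2$. By Theorem~\ref{t:sharp}, arbitrarily $C^r$-small time changes produce natural boundaries arbitrarily close to $\Re\lambda=1-r/2$. So for every $r\geq1$, the coefficient $r/2$ in the bound $h-r\theta/2$ is the largest possible, even among Anosov flows.
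\end{exam}

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

Almost all of the work concerns a single basic set.

\begin{prop}\label{p:basic}
If $K$ is a nontrivial basic set, then $\zeta_K$ continues meromorphically to $\{\Re\lambda>a_r(K)\}$.
\end{prop}

\subsection{Reduction to an almost linear system}
Fix $p,q$ as in~\eqref{e:pq} and put $n=n_s+n_u$. We write points of $\mathbb C^n$ as $z=(x,y)\in\mathbb C^{n_s}\times\mathbb C^{n_u}$ and set $|z|=\max(|x|,|y|)$, with Euclidean norms on the factors.

\begin{defi}
Let $0<\eps,\eta<1\leq\Lambda$. An \textbf{$(\eps,\Lambda,\eta)$-system} is a finite directed graph with the following data for each edge $\alpha$:
\begin{itemize}
\item a number $\tau_\alpha\in[\Lambda^{-1},\Lambda]$, and positive integer multiples $A_\alpha,B_\alpha\leq\Lambda$ of $\eps$;
\item real square matrices $S_\alpha,U_\alpha$ of sizes $n_s,n_u$ with $\|S_\alpha\|\leq e^{-A_\alpha-\eps}$ and $\|U_\alpha\|\leq e^{-B_\alpha-\eps}$;
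\item a map $\Phi_\alpha=(\Phi^s_\alpha,\Phi^u_\alpha,\Phi^0_\alpha):\mathbb R^n\to\mathbb R^{n_s}\times\mathbb R^{n_u}\times\mathbb R$ with $\|\Phi_\alpha\|_{C^r}\leq\eta^2$.
\end{itemize}
\end{defi}

For a path $w=(w_0,\dots,w_{m-1})$ of length $|w|=m\geq1$, we abbreviate $A_{w_j}$ to $A_j$, and similarly for the other data. Put
$$
g_j=\min(pA_j,qB_j),\qquad g(w)=\sum_jg_j,\qquad\tau(w)=\sum_j\tau_j.
$$
An orbit $z_j=(x_j,y_j)$ along $w$ and its duration $T$ are defined by
\begin{equation}\label{e:orbit}
\begin{gathered}
x_{j+1}=S_jx_j+\Phi^s_j(z_j),\qquad y_j=U_jy_{j+1}+\Phi^u_j(z_j),\qquad 0\leq j<m,\\
T=\tau(w)+\sum_{j=0}^{m-1}\Phi^0_j(z_j).
\end{gathered}
\end{equation}
If $w$ is closed, extend all sequences periodically to $\mathbb Z$. The periodic orbits are then the solutions of $z=G\Phi(z)$, where $\Phi(z)_j=\Phi_j(z_j)$ and
\begin{equation}\label{e:green}
(Gv)_k=\Big(\sum_{j<k}S_{k-1}\cdots S_{j+1}v^s_j,\ \sum_{j\geq k}U_k\cdots U_{j-1}v^u_j\Big).
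\end{equation}
For $\eta$ small in terms of $\eps$, the contraction principle gives exactly one real periodic orbit. Let $T(w)$ be its duration and put
$$
Z(\lambda)=\exp\Big(-\sum_{w\text{ closed}}\frac{e^{-\lambda T(w)}}{|w|}\Big),\qquad\Re\lambda\gg1.
$$

\begin{prop}\label{p:model}
Fix $\eps,\Lambda$, $a\in\mathbb R$ and $R>0$. There is $\eta_0>0$, independent of the graph, such that for every $(\eps,\Lambda,\eta)$-system with $\eta\leq\eta_0$ and
\begin{equation}\label{e:summable}
\sum_{\text{all paths }w}e^{-a\tau(w)-g(w)+\eps|w|}<\infty,
\end{equation}
the function $Z$ continues meromorphically to $\mathcal S=\{\Re\lambda>a,\ |\Im\lambda|<R\}$.
\end{prop}

Before proving this, we check that it applies to codings.

\begin{lemm}\label{l:reduce}
Let $(\Sigma,\tau,\pi)$ be a coding in $K$ and let $a>a_r(K)$. There are $\eps,\Lambda$ such that, for every small $\eta>0$, some $(\eps,\Lambda,\eta)$-system satisfies~\eqref{e:summable} and has $Z$ equal to~\eqref{e:coding-zeta}.
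\end{lemm}

\begin{proof}
\emph{Step 1: the rates.} Let $D^m(\omega)$ be the cocycle over $\sigma$ generated by $D(\omega)=d\varphi^{\tau(\omega)}(\pi\omega)$. The sequences of continuous functions
$$
f^s_m=\log\|D^m|_{E_s}\|,\qquad f^u_m=\log\|(D^m|_{E_u})^{-1}\|,\qquad f_m=\max(pf^s_m,qf^u_m)
$$
are subadditive. An ergodic measure $\nu$ on $\Sigma$ induces an ergodic measure $\mu$ on $K$. Since finite-to-one factor maps preserve entropy, $h_\nu=h_\mu\int\tau\,d\nu$. By the subadditive ergodic theorem,
$$
\lim_{m\to\infty}\frac1m\int f_m\,d\nu=-\min\{p\chi_s(\mu),q\chi_u(\mu)\}\int\tau\,d\nu.
$$
Thus $h_\nu+\int(f_N/N-a\tau)\,d\nu$ has a limit as $N\to\infty$ which is at most $(a_r(K)-a)\min\tau<0$. By ergodic decomposition, this holds for all invariant $\nu$. These functions of $\nu$ are upper semicontinuous, and nonincreasing along $N=2^i$. By compactness, for some large $N$ their maximum over $\nu$ is negative.

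Put $A=-f^s_N/N$ and $B=-f^u_N/N$. These functions are positive if $N$ is large. By the variational principle, we can fix $\eps>0$ such that $A,B>3\eps$ and the topological pressure satisfies
\begin{equation}\label{e:pressure}
P_{\rm top}\big(-a\tau-\min(pA,qB)\big)<-(3r+2)\eps.
\end{equation}

Subadditivity gives $f^s_m\leq C-\sum_{j<m}A\circ\sigma^j$, and the same for $f^u_m$ and $B$. Therefore the series
$$
\sum_{m\geq0}e^{2\sum_{j=0}^{m-1}(A(\sigma^j\omega)-\eps)}|D^m(\omega)v|^2,\qquad
\sum_{m\geq0}e^{2\sum_{j=1}^{m}(B(\sigma^{-j}\omega)-\eps)}|D^{-m}(\omega)v|^2
$$
define continuous Euclidean structures on $\pi^*E_s$ and $\pi^*E_u$ respectively. As $\Sigma$ is totally disconnected, both bundles have continuous orthonormal frames. Together these give isomorphisms $J(\omega):\mathbb R^n\to(E_s\oplus E_u)(\pi\omega)$ with
$$
J(\sigma\omega)^{-1}D(\omega)J(\omega)=\diag\big(S(\omega),U(\omega)^{-1}\big),\qquad
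\|S\|\leq e^{-A+\eps},\quad\|U\|\leq e^{-B+\eps}.
$$

\emph{Step 2: the graph.} Take $k$ large. The vertices are the words $\omega_{-k}\dots\omega_k$ occurring in $\Sigma$, and the edges are the words of length $2k+2$ occurring in $\Sigma$. Closed paths of length $m$ correspond to fixed points of $\sigma^m$. Choose a point in the cylinder of each vertex. For an edge $\alpha$, let $\omega,\omega'$ be the points chosen for its initial and final vertices. Then $\sigma\omega$ and $\omega'$ agree in the coordinates $|j|<k$.

Put $\tau_\alpha=\tau(\omega)$, $S_\alpha=S(\omega)$, $U_\alpha=U(\omega)$. Let $A_\alpha,B_\alpha$ be the largest multiples of $\eps$ not exceeding $A(\omega)-2\eps$ and $B(\omega)-2\eps$. The required bounds hold with $\Lambda$ independent of $k$. If $k$ is so large that the potential in~\eqref{e:pressure} varies by less than $\eps$ on each cylinder, then~\eqref{e:pressure} implies~\eqref{e:summable}.

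\emph{Step 3: the nonlinear terms.} Consider the transversals $\iota_\omega(z)=\exp_{\pi\omega}(J(\omega)z)$. The implicit function theorem gives Poincar\'e maps $\Pi_\alpha$ and transition times $t_\alpha$ close to $\tau_\alpha$, with
$$
\varphi^{t_\alpha(z)}(\iota_\omega(z))=\iota_{\omega'}(\Pi_\alpha(z)).
$$
They are defined on a ball about $0$ independent of $\alpha$ and of large $k$. They are uniformly bounded in $C^r$, and their first derivatives are equicontinuous. As $k\to\infty$, uniformly in $\alpha$,
$$
\Pi_\alpha(0)\to0,\qquad t_\alpha(0)-\tau_\alpha\to0,\qquad d\Pi_\alpha(0)-\diag(S_\alpha,U_\alpha^{-1})\to0.
$$
Fix $\vartheta\in C_c^\infty(\mathbb R^n)$ equal to $1$ on $\{|z|\leq1\}$. For small $\kappa>0$ put
$$
\Phi_\alpha(z)=\vartheta(z)\Big(\kappa^{-1}\Pi^s_\alpha(\kappa z)-S_\alpha x,\ \ y-\kappa^{-1}U_\alpha\Pi^u_\alpha(\kappa z),\ \ t_\alpha(\kappa z)-\tau_\alpha\Big).
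$$
On the support of $\vartheta$, the maps $\kappa^{-1}(\Pi_\alpha(\kappa z)-\Pi_\alpha(0))-d\Pi_\alpha(0)z$ and $t_\alpha(\kappa z)-t_\alpha(0)$ tend to $0$ in $C^r$ as $\kappa\to0$, uniformly in $k$ and $\alpha$. Choosing first $\kappa$ small and then $k$ large, we get $\|\Phi_\alpha\|_{C^r}\leq\eta^2$.

Finally, let $\sigma^m\tilde\omega=\tilde\omega$, let $w$ be the corresponding closed path, and let $\iota_j$ be the transversal at its $j$th vertex. For $k$ large we can write $\pi(\sigma^j\tilde\omega)=\varphi^{s_j}(\iota_j(\kappa z_j))$ with $s_j$ small and $|z_j|\leq1$, periodically in $j$. Then
$$
\Pi_j(\kappa z_j)=\kappa z_{j+1},\qquad t_j(\kappa z_j)=\tau(\sigma^j\tilde\omega)+s_j-s_{j+1}.
$$
So $(z_j)$ solves~\eqref{e:orbit} and $T(w)=\sum_{j<m}\tau(\sigma^j\tilde\omega)$.
\end{proof}

We turn to Proposition~\ref{p:model}. Until the end of its proof, the constants $C$ and the required smallness of $\eta$ depend only on $n_s,n_u,p,q,\eps,\Lambda,a,R$. They do not depend on the graph, or on the paths and profiles considered below.

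\subsection{Expansion in frequencies}
Let $\phi$ be a real Schwartz function on $\mathbb R^n$ whose Fourier transform has compact support and equals $1$ near $0$. A \emph{level} is an element of $\{0,\eps,2\eps,\dots\}$. Put $\Phi_\alpha^{[0]}=0$, and $\Phi_\alpha^{[l]}=\Phi_\alpha*\big(e^{nl}\phi(e^l\,\cdot)\big)$ for a level $l>0$.

On $\mathbb R^n$ we have $\|\Phi^{[l]}_\alpha\|_{C^1}\leq C\eta^2$. Taylor's formula gives $|\Phi_\alpha^{[l]}-\Phi_\alpha|\leq C\eta^2e^{-rl}$, because the higher moments of $\phi$ vanish. Also $\Phi^{[l]}_\alpha$ is entire of exponential type at most $Ce^l$. By Bernstein's inequalities, on the tube $|\Im z|\leq3e^{-l}$ we have
\begin{equation}\label{e:smoothing}
\begin{gathered}
|\Phi_\alpha^{[l]}|+|d\Phi_\alpha^{[l]}|\leq C\eta^2,\\
|\Phi_\alpha^{[l]}-\Phi_\alpha^{[l-\eps]}|+e^{-l}|d(\Phi_\alpha^{[l]}-\Phi_\alpha^{[l-\eps]})|\leq C\eta^2e^{-rl}\qquad(l>0).
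\end{gathered}
\end{equation}

\begin{defi}
Let $w$ be a path of length $m$. A \textbf{profile} is a sequence of levels $L_0,\dots,L_m$ such that
$$
-B_j\leq L_{j+1}-L_j\leq A_j\qquad(0\leq j<m).
$$
We use two kinds of pairs $(w,L)$.
\begin{itemize}
\item In a \textbf{cycle}, $w$ is closed, $L_m=L_0$, and the set of sites is $\mathbb Z/m\mathbb Z$. The cycle is \textbf{positive} if $L$ vanishes nowhere.
\item In a \textbf{block}, the set of sites is $\{0,\dots,m\}$, and $L$ vanishes exactly at $0$ and $m$.
\end{itemize}
A site $j$ with $L_j>0$ is a \textbf{peak} if $L_j>L_{j-1}-B_{j-1}$ and $L_j>L_{j+1}-A_j$. The set of peaks is denoted by $P=P(L)$.
\end{defi}

Assign the cost $A_j$ to the step $j\to j+1$ and the cost $B_j$ to the step $j+1\to j$. Let $d(i,k)$ be the least cost of a walk from the site $i$ to the site $k$. This function satisfies the triangle inequality but need not be symmetric. Every profile satisfies $L_k\leq L_i+d(i,k)$. Moreover,
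\begin{equation}\label{e:envelope}
L_j=\max\big(\{0\}\cup\{L_i-d(j,i):i\in P\}\big).
\end{equation}
Indeed, if $L_j>0$ and $j$ is not a peak, then there is a step from $j$ along which $L$ increases by exactly the cost of the step. A sequence of such steps must end at a peak.

For $t\in\mathbb C^P$ put
$$
\Phi_j^t=\Phi_j^{[L_j]}\quad(j\notin P),\qquad
\Phi^t_j=\Phi_j^{[L_j-\eps]}+t_j\big(\Phi_j^{[L_j]}-\Phi_j^{[L_j-\eps]}\big)\quad(j\in P).
$$
Consider~\eqref{e:orbit} with $\Phi_j^t$ in place of $\Phi_j$. For a cycle we impose periodicity. For a block we prescribe $\xi=(x_0,y_m)\in\mathbb C^n$ with $|\xi|<2$. In both cases the problem reads
\begin{equation}\label{e:fixed}
z=z^{\rm lin}+G\Phi^t(z).
\end{equation}
For a cycle, $z^{\rm lin}=0$. For a block, $z^{\rm lin}_k=(S_{k-1}\cdots S_0x_0,\,U_k\cdots U_{m-1}y_m)$, and the sums in~\eqref{e:green} are restricted to $0\leq j<m$.

\begin{lemm}\label{l:solve}
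Suppose that
\begin{equation}\label{e:polydisc}
|t_j|\leq\eta^{-1}e^{(r-1)L_j}\qquad(j\in P).
\end{equation}
Then~\eqref{e:fixed} has exactly one solution with $|\Im z_j|\leq3e^{-L_j}$ for all $j$. It is holomorphic in $(t,\xi)$. The vectors $\Theta_k=\Phi_k^t(z_k)$, $0\leq k<m$, satisfy
\begin{equation}\label{e:influence}
|\Theta_k|\leq C\eta,\qquad|\partial_{t_i}\Theta_k|\leq C\eta^2e^{-rL_i-d(i,k)}\quad(i\in P).
\end{equation}
\end{lemm}

\begin{proof}
Let $\rho$ be a positive function on the sites with $\rho_{j+1}\geq e^{-A_j}\rho_j$ and $\rho_j\geq e^{-B_j}\rho_{j+1}$. If $|v_j|\leq\rho_j$ for all $j$, then the $j$th term in~\eqref{e:green} is at most $Ce^{-\eps|j-k|}\rho_k$. Hence
\begin{equation}\label{e:weighted}
\sup_k|(Gv)_k|/\rho_k\leq C\sup_j|v_j|/\rho_j.
\end{equation}
This applies to $\rho_j=1$, to $\rho_j=e^{-L_j}$, and to $\rho_j=e^{-d(i,j)}$ for any fixed $i$.

By~\eqref{e:smoothing} and~\eqref{e:polydisc}, on the tube $|\Im z|\leq3e^{-L_j}$ we have
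$$
|\Phi_j^t|+|d\Phi_j^t|\leq C\eta,\qquad|\Im\Phi_j^t|\leq C\eta e^{-L_j}.
$$
For a block, $L_k\leq\min(d(0,k),d(m,k))$, so $|z^{\rm lin}_k|\leq2e^{-L_k}$. Since $G$ is real, \eqref{e:weighted} shows that the right side of~\eqref{e:fixed} preserves the product of the tubes. It is a contraction of this closed convex set in the supremum norm. This gives existence, uniqueness, holomorphy and the first bound in~\eqref{e:influence}.

Differentiating gives $\partial_{t_i}\Theta=d\Phi^t\,G\,\partial_{t_i}\Theta+(\partial_{t_i}\Phi^t)(z)$. The last term is supported at the site $i$ and has size at most $C\eta^2e^{-rL_i}$. The second bound follows from~\eqref{e:weighted} with $\rho_j=e^{-d(i,j)}$.
\end{proof}

Every function $u$ on $\{0,1\}^P$ has a unique expansion $u=\sum_{Q\subset P}u_Q\prod_{j\in Q}t_j$. Its top coefficient $u_P$ is the result of taking the difference between $t_j=1$ and $t_j=0$ in every variable. For a cycle, let $T$ be the duration of the orbit in Lemma~\ref{l:solve}, restricted to $t\in\{0,1\}^P$, and put
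$$
W(w,L)=\big(e^{-\lambda T}\big)_P.
$$

\begin{lemm}\label{l:expand}
For every closed path $w$,
$$
e^{-\lambda T(w)}=\lim_{M\to\infty}\ \sum_{L:\ (w,L)\text{ is a cycle},\ \max L\leq M}W(w,L).
$$
\end{lemm}

\begin{proof}
For an arbitrary vector of levels $l=(l_j)_{j\in\mathbb Z/m\mathbb Z}$, let $V(l)$ be the value of $e^{-\lambda T}$ on the real periodic orbit of the system with nonlinear terms $\Phi_j^{[l_j]}$. Put $V=0$ if some entry is negative. Let $\nabla$ be the product of the backward differences with step $\eps$ in all $m$ variables. For a level $M$,
$$
\sum_{\max l\leq M}\nabla V(l)=V(M,\dots,M).
$$
This tends to $e^{-\lambda T(w)}$, because $\Phi_j^{[M]}\to\Phi_j$ uniformly.

A minimum of periodic profiles is a periodic profile, so there is a least periodic profile $\hat l\geq l$. Constants are profiles, so $\max\hat l=\max l$. We claim that $\hat l=L$ if and only if $l\leq L$ with equality on $P(L)$. The condition is sufficient by~\eqref{e:envelope}. It is necessary because lowering $L$ by $\eps$ at one peak leaves a profile.

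Now sum $\nabla V(l)$ over all $l$ with $\hat l=L$. At sites outside $P$, the differences telescope to evaluation at the level $L_j$. At a peak, the difference between the levels $L_j$ and $L_j-\eps$ remains. The result is $W(w,L)$.
\end{proof}

\subsection{The main estimate}
Fix $\beta>0$ with $2\beta(1+r\Lambda)\leq\eps/2$. For a set of sites $I$ put $g(I)=\sum_{j\in I}g_j$, with $g_m=0$ in the case of a block. For nonempty $Q\subset P$ put
$$
I_Q=\bigcup_{i\in Q}\{j:d(j,i)<L_i\},\qquad
\mathfrak m(Q)=\eta^{-|Q|/2}\exp\Big(\beta\max_QL+(1-2\beta)g(I_Q)\Big),
$$
and let $\mathfrak m(\emptyset)=1$. Then $1\leq\mathfrak m(Q\cup Q')\leq\mathfrak m(Q)\mathfrak m(Q')$. Consequently
$$
\|u\|_*=\sum_{Q\subset P}|u_Q|\,\mathfrak m(Q)
$$
is a Banach algebra norm on functions on $\{0,1\}^P$, and it dominates the supremum norm. We use the same formula for functions with vector or matrix values.

\begin{lemm}\label{l:key}
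There is $\delta=\delta(\eta)$, tending to $0$ with $\eta$, such that $\|\Theta_k\|_*\leq\delta$ for every cycle or block, every $k$ and every $\xi$.
\end{lemm}

\begin{proof}
The term $Q=\emptyset$ is at most $C\eta$. For $Q\neq\emptyset$ put
$$
H=\max_{i\in Q}\big(L_i+d(i,k)\big),\qquad E=H+(r-1)\sum_{j\in Q}L_j.
$$
The coefficient $(\Theta_k)_Q$ is the integral of $\big(\prod_{j\in Q}\partial_{t_j}\big)\Theta_k$ over $[0,1]^Q$, with the other variables set to $0$. Apply~\eqref{e:influence} at an index $i$ attaining $H$. In the remaining variables of $Q$, apply Cauchy's inequality on discs of radii $\frac12\eta^{-1}e^{(r-1)L_j}$. This gives
\begin{equation}\label{e:coefficient}
|(\Theta_k)_Q|\leq(C\eta)^{|Q|}e^{-E}.
\end{equation}

Next, for every site $i$ and every $b\geq0$,
\begin{equation}\label{e:ball}
g\big(\{j:d(j,i)\leq b\}\big)\leq pb+qb+C=rb+C.
\end{equation}
Indeed, apart from at most one site, this set is covered by an interval to the left of $i$ on which $\sum A_j\leq b$ and an interval starting at $i$ on which $\sum B_j\leq b$.

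We use~\eqref{e:ball} in two ways. Applying it to each $i\in Q$ gives
$$
g(I_Q)\leq r\sum_{i\in Q}L_i+C|Q|.
$$
On the other hand, the triangle inequality gives $I_Q\subset\{j:d(j,k)\leq H\}$, so
$$
g(I_Q)\leq rH+C.
$$
Averaging these two bounds with weights $(r-1)/r$ and $1/r$, we obtain $g(I_Q)\leq E+C|Q|$. Since $\max_QL\leq H\leq E$, it follows from~\eqref{e:coefficient} that
$$
|(\Theta_k)_Q|\,\mathfrak m(Q)\leq(C\eta^{1/2})^{|Q|}e^{-\beta H}.
$$

If $N-1<H\leq N$, then $Q$ is contained in $\{i:d(i,k)\leq N\}$, a set of at most $CN$ sites. Therefore
$$
\|\Theta_k\|_*\leq C\eta+\sum_{N\geq1}e^{-\beta(N-1)}\Big((1+C\eta^{1/2})^{CN}-1\Big).
$$
The right side tends to $0$ with $\eta$, by dominated convergence.
\end{proof}

Since $T-\tau(w)=\sum_k\Theta_k^0$, we have $\|T-\tau(w)\|_*\leq\delta m$. Hence $\|e^{-\lambda T}\|_*\leq\exp(-\tau(w)\Re\lambda+|\lambda|\delta m)$. Take $\eta$ so small that $\delta(R+|a|)\leq\eps/2$ and $\delta\leq1/(2\Lambda)$. On $\mathcal S$ we have $|\lambda|\leq R+|a|+(\Re\lambda-a)$, so
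\begin{equation}\label{e:exponential}
\|e^{-\lambda T}\|_*\leq e^{-(\Re\lambda-a)/(2\Lambda)}\,e^{-a\tau(w)+\eps m/2},\qquad\lambda\in\mathcal S.
\end{equation}
Top coefficients satisfy $|u_P|\leq\|u\|_*/\mathfrak m(P)$. To sum this bound over profiles we use

\begin{lemm}\label{l:count}
Fix a path $w$ of length $m$. Let $L$ run over the profiles for which $(w,L)$ is a block, or over those for which it is a positive cycle. Then
$$
\sum_L\mathfrak m(P(L))^{-1}\leq Ce^{-g(w)+\eps m/2}.
$$
\end{lemm}

\begin{proof}
By~\eqref{e:envelope}, the set $I_P$ contains every site where $L>0$, and a positive maximum of $L$ is attained on $P$. Also $g(w)\leq r\Lambda m$. So
$$
\mathfrak m(P)^{-1}\leq C\eta^{|P|/2}e^{-\beta\max L}\,e^{-g(w)+2\beta r\Lambda m}.
$$
This includes the case $P=\emptyset$, which occurs only for blocks with $m=1$.

Again by~\eqref{e:envelope}, a profile is determined by its peaks $0\leq j_1<\dots<j_\nu<m$ and their levels. The sum of $e^{-\beta L_{j_1}}$ over all values of $L_{j_1}$ is at most $C$. Given $L_{j_i}$, there are at most $C(j_{i+1}-j_i)\leq Ce^{\beta(j_{i+1}-j_i)}$ choices of $L_{j_{i+1}}$. Hence, for small $\eta$,
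$$
\sum_L\eta^{|P|/2}e^{-\beta\max L}\leq e^{\beta m}(1+C\eta^{1/2})^m\leq e^{2\beta m}.
$$
The lemma follows from the choice of $\beta$.
\end{proof}

\subsection{Fredholm determinants}
To split a cycle at the zeros of its profile, we need two identities. They are forms of the holomorphic fixed point formula and of the exterior algebra identity used in~\cite{Ruelle,Rugh,Fried}. We write $\langle v,v'\rangle=\sum v_\nu\overline{v'_\nu}$.

\begin{lemm}\label{l:residue}
Let $\mathbb B$ be a product of closed Euclidean unit balls in spaces $\mathbb C^{k_i}$, with the maximum norm on the product. Let $u$ and $\mathbf F=(\mathbf F_i)$ be holomorphic near $\mathbb B$, with $|\mathbf F|,\|d\mathbf F\|\leq c<1$ on $\mathbb B$. If $v^*\in\mathbb B$ is the fixed point of $\mathbf F$, then
$$
u(v^*)=\int\frac{u(v)\det(I-d\mathbf F(v))}{\prod_i(1-\langle\mathbf F_i(v),v_i\rangle)^{k_i}}\,dv,
$$
where $dv$ is the product of the invariant probability measures on the unit spheres.
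\end{lemm}

\begin{proof}
Replace $\mathbf F$ by $t\mathbf F$. Both sides are holomorphic in $|t|<1/c$, so it suffices to treat small $t$. The monomials $v^\nu$ are orthogonal in $L^2(dv)$, and the Szeg\H o kernel has the expansion
$$
\prod_i(1-\langle v_i',v_i\rangle)^{-k_i}=\sum_\nu (v')^\nu\,\overline{v^\nu}\,\|v^\nu\|_{L^2}^{-2}.
$$
So the integral is the sum over $\nu$ of the Taylor coefficient of $v^\nu$ in $u\det(I-t\,d\mathbf F)(t\mathbf F)^\nu$. Let $k=\sum k_i$, and write $v^{(j)}$, $1\leq j\leq k$, for the scalar coordinates. By Cauchy's formula on a fixed small torus, for small $t$ this sum equals
$$
\frac1{(2\pi i)^k}\oint\frac{u\,\det(I-t\,d\mathbf F)}{\prod_j(v^{(j)}-t\mathbf F^{(j)})}\,dv^{(1)}\cdots dv^{(k)}.
$$
On the torus, $|t\mathbf F^{(j)}|<|v^{(j)}|$. By the multidimensional Rouch\'e theorem and logarithmic residue formula~\cite{AY}, the last integral is the value of $u$ at the unique zero of $v-t\mathbf F(v)$.
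\end{proof}

\begin{lemm}\label{l:det}
There are polynomial maps $\mathcal D_\ell:\operatorname{End}(\mathbb C^n)\to\operatorname{End}(\bigwedge^\ell\mathbb C^n)$, $0\leq\ell\leq n$, with the following property. Given $H_i\in\operatorname{End}(\mathbb C^n)$ for $i\in\mathbb Z/N\mathbb Z$, define $\mathbf H$ on $(\mathbb C^n)^{N}$ by $\big((\mathbf Hz)^s_{i+1},(\mathbf Hz)^u_i\big)=H_i(x_i,y_{i+1})$. Then
$$
\det(I-\mathbf H)=\sum_{\ell=0}^n(-1)^{\ell+n_u}\tr\big(\mathcal D_\ell(H_{N-1})\cdots\mathcal D_\ell(H_0)\big).
$$
\end{lemm}

\begin{proof}
Write $H$ in block form with respect to $\mathbb C^{n_s}\oplus\mathbb C^{n_u}$, and put
$$
M^+=\begin{pmatrix}I&-H^{su}\\0&H^{uu}\end{pmatrix},\qquad
M^-=\begin{pmatrix}H^{ss}&0\\-H^{us}&I\end{pmatrix},\qquad M=(M^+)^{-1}M^-.
$$
Define $\mathcal D_\ell(H)=\det M^+\cdot\bigwedge^\ell M$. By Jacobi's formula for the minors of an inverse, this is a polynomial in $H$. We may therefore assume that all $M_i^+$ are invertible.

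The linear map whose $(i+1)$st component is $M_i^+z_{i+1}-M_i^-z_i$ has determinant
$$
\Big(\prod_i\det M_i^+\Big)\det(I-M_{N-1}\cdots M_0)=\sum_\ell(-1)^\ell\tr\big(\mathcal D_\ell(H_{N-1})\cdots\mathcal D_\ell(H_0)\big).
$$
This map is obtained from $I-\mathbf H$ by shifting the $u$-components of the output cyclically and changing their signs. That operation has determinant $\big((-1)^{N-1}(-1)^N\big)^{n_u}=(-1)^{n_u}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:model}]
Let $c=(w,L)$ be a block. Lemma~\ref{l:solve} defines its duration $T_c(\xi,t)$ and its output $F_c(\xi,t)=(F_c^s,F_c^u)=(x_m,y_0)$. By~\eqref{e:fixed} and Lemma~\ref{l:key}, on $|\xi|<2$ the map $F_c$ differs by at most $C\delta$, in the norm $\|\cdot\|_*$, from a linear map which is independent of $t$ and has norm at most $e^{-2\eps}$. By Cauchy's inequalities in $\xi$, for small $\eta$ we get
\begin{equation}\label{e:output}
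\|F_c(\xi)\|_*\leq e^{-\eps},\qquad\|d_\xi F_c(\xi)\|_*\leq e^{-\eps}\qquad(|\xi|\leq1).
\end{equation}

Let $\mathbb S=\{(x,y)\in\mathbb C^n:|x|=|y|=1\}$, with its invariant probability measure. For $z=(x,y)$ and $z'=(x',y')$ in $\mathbb S$, put $\xi=(x,y')$ and
$$
k_c^\ell(z',z)=\left(\frac{e^{-\lambda T_c(\xi)}\,\mathcal D_\ell(d_\xi F_c(\xi))}{(1-\langle F_c^s(\xi),x'\rangle)^{n_s}\,(1-\langle F_c^u(\xi),y\rangle)^{n_u}}\right)_{\!P}.
$$
By~\eqref{e:output} and the Neumann series, the factors other than $e^{-\lambda T_c}$ have norm $\|\cdot\|_*$ at most $C$. Thus~\eqref{e:exponential}, Lemma~\ref{l:count} and~\eqref{e:summable} give
\begin{equation}\label{e:kernel-sum}
\sum_c\sup_{\mathbb S\times\mathbb S}|k_c^\ell|\leq Ce^{-(\Re\lambda-a)/(2\Lambda)}\sum_we^{-a\tau(w)-g(w)+\eps|w|}<\infty,
\end{equation}
with uniform convergence on $\mathcal S$. For the same reasons,
$$
\mathcal R(\lambda)=\sum_{\text{positive cycles }(w,L)}\frac{W(w,L)}{|w|}
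$$
converges absolutely and is holomorphic on $\mathcal S$.

Let $\mathcal V$ be the vertex set, with counting measure. Define a matrix kernel on $\mathcal V\times\mathbb S$ by
$$
\mathcal L_\ell\big((v',z'),(v,z)\big)=\sum_{\text{blocks }c\text{ from }v\text{ to }v'}k_c^\ell(z',z).
$$
It is continuous, and holomorphic in $\lambda\in\mathcal S$. By Hadamard's inequality, its classical Fredholm determinant $\det(I-\mathcal L_\ell)$ is holomorphic on $\mathcal S$. For large $\Re\lambda$ the sum~\eqref{e:kernel-sum} is small, and then
$$
\det(I-\mathcal L_\ell)=\exp\Big(-\sum_{N\geq1}\frac1N\tr\mathcal L_\ell^N\Big).
$$
Here $\tr\mathcal L_\ell^N$ denotes the integral over the diagonal of the matrix trace of the iterated kernel. In particular, these determinants do not vanish identically.

Consider now a cycle $(w,L)$ whose profile has exactly $N\geq1$ zeros. They cut it into blocks $c_0,\dots,c_{N-1}$, and $P$ is the disjoint union of the peak sets of these blocks. Fix $t\in\{0,1\}^P$ and define $\mathbf F$ by
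$$
\big(\mathbf F(z)^s_{i+1},\mathbf F(z)^u_i\big)=F_{c_i}(x_i,y_{i+1}),\qquad i\in\mathbb Z/N\mathbb Z.
$$
The periodic orbit of the cycle is real and has size $O(\eta)$. By the uniqueness in Lemma~\ref{l:solve}, it restricts to the orbit of each block with the corresponding boundary data. So its values at the zeros of $L$ form the fixed point of $\mathbf F$, and its duration is $\sum_iT_{c_i}$ evaluated at that point.

By~\eqref{e:output}, we may apply Lemma~\ref{l:residue} with $u=\exp(-\lambda\sum_iT_{c_i})$. We expand the determinant by Lemma~\ref{l:det}. Then we take the top coefficient in $t$, which factorizes because different blocks depend on disjoint sets of variables. The result is
$$
W(w,L)=\sum_{\ell=0}^n(-1)^{\ell+n_u}\int_{\mathbb S^N}\tr\big(k^\ell_{c_{N-1}}(z_0,z_{N-1})\cdots k^\ell_{c_0}(z_1,z_0)\big)\,dz_0\cdots dz_{N-1}.
$$

Cycles of length $m$ with $N$ zeros, one of them marked, are in bijection with closed chains $(c_0,\dots,c_{N-1})$ of total length $m$ with one of the $m$ sites marked as the origin. Hence the sum of $W(w,L)/|w|$ over cycles with $N$ zeros equals $N^{-1}\sum_\ell(-1)^{\ell+n_u}\tr\mathcal L_\ell^N$. For $\lambda\in\mathcal S$ with large real part, all these sums, including the sum over $N$, converge absolutely by~\eqref{e:kernel-sum}. Lemma~\ref{l:expand} then gives
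$$
Z(\lambda)=e^{-\mathcal R(\lambda)}\prod_{\ell=0}^n\det\big(I-\mathcal L_\ell(\lambda)\big)^{(-1)^{\ell+n_u}}.
$$
The right side is meromorphic on $\mathcal S$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:basic}]
Fix a coding in $K$, $a>a_r(K)$ and $R>0$. Take $\eps,\Lambda$ from Lemma~\ref{l:reduce}, then $\eta_0$ from Proposition~\ref{p:model}, and then a system from Lemma~\ref{l:reduce} with $\eta\leq\eta_0$. We find that~\eqref{e:coding-zeta} is meromorphic in $\{\Re\lambda>a,\ |\Im\lambda|<R\}$. Let $R\to\infty$ and $a\to a_r(K)$, and apply Proposition~\ref{p:bowen}.
\end{proof}

To finish the proof of Theorem~\ref{t:main}, note that $\zeta_K$ is entire when $K$ is a single closed orbit. By Proposition~\ref{p:spectral}, $\zeta$ is the product of finitely many functions $\zeta_K$. By Proposition~\ref{p:basic} and~\eqref{e:compare}, each of them is meromorphic in the half-plane~\eqref{e:simple}.\qed

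\section{Proof of Theorem~\ref{t:sharp}}\label{s:sharp}

In this section $\dim\mathcal M=3$ and $K$ is a nontrivial basic set, so $E_s$ and $E_u$ are line bundles. We first construct perturbations which leave short periods unchanged and have a large total effect on slightly longer ones.

\begin{prop}\label{p:bump}
For every $\eps>0$ there are arbitrarily large $T$ and functions $\psi\geq0$ with $\|\psi\|_{C^r}\leq1$, such that $\psi$ vanishes on all closed orbits in $K$ with $T_\gamma\leq T$ and
$$
\sum_{\gamma\subset K,\ T_\gamma\leq(1+\eps)T}\ \int_\gamma\psi\,dt\geq e^{(a_r(K)-\eps)T}.
$$
\end{prop}

\begin{proof}
It suffices to take $\eps$ small and to prove the conclusion with $C\eps$ in place of $\eps$. The constants $C$ in this proof do not depend on $\eps$.

\emph{Step 1: a family of closed orbits.} By~\eqref{e:pq}, there are ergodic measures $\mu_1,\mu_2$ for which $h_{\mu_1}-p\chi_s(\mu_1)$ and $h_{\mu_2}-q\chi_u(\mu_2)$ are at least $a_r(K)-\eps$. For a large parameter $L$ put
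$$
T_0=\eps L,\qquad T_1=L/\chi_s(\mu_1),\qquad T_2=L/\chi_u(\mu_2),\qquad T=T_1+T_2.
$$
Then $C^{-1}L\leq T\leq CL$ and, since $p+q=r$,
\begin{equation}\label{e:balance}
h_{\mu_1}T_1+h_{\mu_2}T_2-rL\geq(a_r(K)-\eps)T.
\end{equation}

Take $\delta>0$ small. In particular, we require that $\log\|d\varphi^1|_{E_s}\|$ and $\log\|d\varphi^1|_{E_u}\|$ differ by at most $\eps$ at points of $K$ at distance at most $\delta$. By the ergodic theorem and Proposition~\ref{p:glue}(2), for large $L$ there are $(T_i,10\delta)$-separated sets $Y_i\subset K$, $i=1,2$, with $\#Y_i\geq e^{(h_{\mu_i}-\eps)T_i}$ and
$$
\|d\varphi^{T_1}|_{E_s}\|\geq e^{-(1+\eps)L}\ \text{ on }Y_1,\qquad
\|d\varphi^{T_2}|_{E_u}\|\leq e^{(1+\eps)L}\ \text{ on }Y_2.
$$
Since $h(K)>0$, there is also a $(T_0,10\delta)$-separated set $Y_0\subset K$ whose size grows exponentially with $L$. Put $\delta'=\delta/(1+\sup|X|)$.

For each $(x_1,x_2)\in Y_1\times Y_2$, choose $x_0\in Y_0$ such that
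\begin{equation}\label{e:marker}
\dist_{T_0}(x_0,\varphi^sx_i)>4\delta\qquad(0\leq s\leq T_i,\ i=1,2).
\end{equation}
This is possible because each interval of values of $s$ of length $\delta'$ excludes at most one point of $Y_0$, and $O(L/\delta')$ such intervals suffice.

Apply Proposition~\ref{p:glue}(1) to the five points $x_0,x_0,x_0,x_1,x_2$ with times $T_0,T_0,T_0,T_1,T_2$. We get a point $y$ and times $0=s_1<\dots<s_6$. The point $y$ is periodic, with period at most $s_6\leq(1+C\eps)T$. Put $y^*=\varphi^{s_5}y$.

\emph{Step 2: no short closed orbit comes close to $y^*$.} For large $L$,
\begin{equation}\label{e:growth}
\begin{aligned}
\|d\varphi^t|_{E_u(y^*)}\|&\leq e^{(1+C\eps)L}&&(0\leq t\leq T_2),\\
\|d\varphi^{-t}|_{E_s(y^*)}\|&\leq e^{(1+C\eps)L}&&(0\leq t\leq s_5).
\end{aligned}
\end{equation}
At $t=T_2$ and $t=s_5$ this follows from the choices of $Y_i$ and $\delta$, since $s_5-T_1\leq C\eps L$ and norms on line bundles are multiplicative. The intermediate times follow from~\eqref{e:hyp}.

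Fix $N$ such that $\|d\varphi^N\|\leq e^{\eps N}\|d\varphi^N|_{E_u}\|$ and $\|d\varphi^{-N}\|\leq e^{\eps N}\|d\varphi^{-N}|_{E_s}\|$ on $K$. By uniform continuity of $d\varphi^N$, the map $\varphi^N$ multiplies small distances to a point $x\in K$ by at most $e^{2\eps N}\|d\varphi^N|_{E_u(x)}\|$. The same holds for $\varphi^{-N}$ and $E_s$. Iterating and using~\eqref{e:growth}, we find $C_1$, independent of $\eps$, such that with $\rho=e^{-(1+C_1\eps)L}$ and $L$ large,
$$
\dist(x,y^*)\leq\rho\quad\Longrightarrow\quad\dist(\varphi^tx,\varphi^ty^*)\leq\delta\quad\text{for }-s_5\leq t\leq T_2.
$$

Suppose that such a point $x$ has period at most $T$. For small $\eps$ we have $2s_4\leq T$, so some multiple $s$ of this period lies in $[s_4,T]$. The intervals $[s+s_j,s+s_j+T_0]$, $j=1,3$, lie in $[s_4,s_5+T_2]$ and are at least $T_0>D$ apart. Hence one of them misses the gap $[s_4+T_1,s_5]$.

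For this $j$, the point $\varphi^{s+s_j}y$ is $\delta$-close in $\dist_{T_0}$ to some $\varphi^{s'}x_i$ with $i\in\{1,2\}$ and $0\leq s'\leq T_i$. It is also $2\delta$-close to $\varphi^{s_j}y$, because $\varphi^sx=x$. Finally, $\varphi^{s_j}y$ is $\delta$-close to $x_0$. This contradicts~\eqref{e:marker}. So no closed orbit with $T_\gamma\leq T$ comes within $\rho$ of $y^*$.

\emph{Step 3: the function $\psi$.} By the pigeonhole principle, we can keep a proportion of the pairs $(x_1,x_2)$, bounded below independently of $L$, for which the numbers $s_5-s_4$ differ from each other by at most $\delta'$. The arcs $\{\varphi^ty^*:0\leq t\leq\delta'\}$ of these pairs are disjoint. Indeed, if the arcs of $(x_1,x_2)$ and $(x_1',x_2')$ meet, then $\dist_{T_i}(x_i,x_i')\leq4\delta$ for $i=1,2$, so the pairs coincide.

Let $\Gamma$ be the union of these arcs. By Step~2, closed orbits with $T_\gamma\leq T$ stay at distance at least $\rho/C$ from $\Gamma$. Mollifying the indicator of a neighborhood of $\Gamma$ at a scale comparable to $\rho$, and normalizing, we obtain $\psi\geq0$ which vanishes on these orbits and satisfies
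$$
\|\psi\|_{C^r}\leq1,\qquad\psi\geq\rho^r/C\ \text{ on }\Gamma.
$$
The sum of $\int_\gamma\psi\,dt$ over $T_\gamma\leq(1+C\eps)T$ is therefore at least $c\rho^r\,\#Y_1\,\#Y_2$, with $c>0$ independent of $L$. By~\eqref{e:balance}, this is at least $e^{(a_r(K)-C\eps)T}$ for large $L$.
\end{proof}

Let $\mathcal F=C^r(\mathcal M;(0,\infty))$, which is a Baire space. For $f\in\mathcal F$, write $\zeta_f$, $a(f)$, $h(f)$ for $\zeta_K$, $a_r(K)$, $h(K)$ computed for $X/f$.

Call a pair $(b,\Omega)$ \emph{rational} if $b$ is a positive integer and $\Omega$ is a connected union of $\{\Re\lambda>b\}$ and finitely many open discs with rational centers and radii. Put
$$
v(b,\Omega)=\sup\big\{u(b+1):\ u\text{ subharmonic on }\Omega,\ u(\lambda)\leq\min(0,\,b-\Re\lambda)\big\}.
$$
For an integer $m\geq1$, let $\mathcal N(b,\Omega,m)$ be the set of $f\in\mathcal F$ such that
\begin{itemize}
\item $h(f)\leq b-1$;
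\item $\zeta_f$ extends holomorphically to $\Omega$, with $|\zeta_f|\leq m$;
\item $v(b,\Omega)\leq a(f)-(b+1)-1/m$.
\end{itemize}
There are countably many such sets. They are closed by Montel's theorem, since $a(f)$, $h(f)$, and the values $\zeta_f(\lambda)$ for large $\Re\lambda$ depend continuously on $f$.

\begin{lemm}\label{l:cover}
If $\zeta_f$ continues meromorphically across a point of the line $\Re\lambda=a(f)$, then $f$ belongs to some $\mathcal N(b,\Omega,m)$.
\end{lemm}

\begin{proof}
Put $a=a(f)$ and fix an integer $b\geq h(f)+1$. By Proposition~\ref{p:basic}, $\zeta_f$ is meromorphic on the union $\Omega'$ of $\{\Re\lambda>a\}$ and a disc centered on $\{\Re\lambda=a\}$. Let $\Omega''$ be $\Omega'$ with the poles removed. This connected set is an increasing union of sets $\Omega_j$ such that $(b,\Omega_j)$ is rational and $\zeta_f$ is bounded on $\Omega_j$. It suffices to show that $v(b,\Omega_j)<a-(b+1)$ for some $j$.

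Otherwise there are subharmonic functions $u_j\leq\min(0,b-\Re\lambda)$ on $\Omega_j$ with $u_j(b+1)\geq a-(b+1)-1/j$. By the compactness theorem for subharmonic functions~\cite[Theorem~4.1.9]{Hormander}, a subsequence converges in $L^1_{\rm loc}(\Omega'')$ to a subharmonic function $u$ with
$$
u\leq\min(0,b-\Re\lambda),\qquad u(b+1)\geq a-(b+1).
$$
Being bounded above, $u$ extends subharmonically to $\Omega'$, with the same upper bound.

The subharmonic function $\tilde u=u+\Re\lambda-a$ satisfies $\tilde u\leq\min(\Re\lambda-a,\,b-a)$. By the Phragm\'en--Lindel\"of principle, $\tilde u\leq0$ on $\{\Re\lambda>a\}$, and hence on all of $\Omega'$. Since $\tilde u(b+1)\geq0$, the maximum principle gives $\tilde u\equiv0$. But $\tilde u<0$ on the left half of the disc, a contradiction.
\end{proof}

\begin{lemm}\label{l:meagre}
Each $\mathcal N(b,\Omega,m)$ has empty interior.
\end{lemm}

\begin{proof}
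Suppose that $f$ is an interior point. Take $\eps>0$ with $(b+2)\eps<1/m$, and let $T,\psi$ be given by Proposition~\ref{p:bump} for the flow of $X/f$. Periods and orbit integrals below refer to this flow, and all constants are independent of $T$ and $\psi$.

For a fixed small $c>0$, the function $f'=f(1+c\psi)$ lies in $\mathcal N(b,\Omega,m)$. The periods for $X/f'$ are $T'_\gamma=T_\gamma+c\int_\gamma\psi\,dt$. We have
$$
F:=\zeta_{f'}-\zeta_f=\zeta_f\,(e^\Delta-1),\qquad
\Delta(\lambda)=\sum_{\gamma\subset K,\ T_\gamma>T}\ \sum_{k\geq1}\frac{e^{-\lambda kT_\gamma}-e^{-\lambda kT'_\gamma}}k,
$$
where the series converges for $\Re\lambda\geq b$ and satisfies $|\Delta(\lambda)|\leq Ce^{T(b-\Re\lambda)}$ there. Also $|F|\leq2m$ on $\Omega$. So, for a suitable $C$, the function $T^{-1}\log|F/C|$ is admissible in the definition of $v(b,\Omega)$. Therefore
$$
|F(b+1)|\leq Ce^{(a(f)-b-1-1/m)T}.
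$$

On the other hand, all terms of $\Delta(b+1)$ are nonnegative. Keep those with $k=1$ and $T_\gamma\leq(1+\eps)T$. For them $\int_\gamma\psi\,dt\leq CT$. Using $1-e^{-x}\geq x/(1+x)$ and Proposition~\ref{p:bump}, we get
$$
F(b+1)\geq\zeta_f(b+1)\,\Delta(b+1)\geq\frac1{CT}\,e^{(a(f)-b-1-(b+2)\eps)T}.
$$
The two bounds are incompatible for large $T$.
\end{proof}

By Lemma~\ref{l:meagre}, the complement of the union of the closed sets $\mathcal N(b,\Omega,m)$ is residual in $\mathcal F$. By Lemma~\ref{l:cover}, for every $f$ in this complement the line $\Re\lambda=a(f)$ is a natural boundary of $\zeta_f$. This proves Theorem~\ref{t:sharp}.\qed

\end{document}
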